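\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Arg}{Arg}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Contact-type energies of the restricted three-body problem]{The Contact-Type Energy Levels of the Circular Restricted Three-Body Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the regular energies $c$ at which the regularized energy hypersurface of the circular restricted three-body problem is of contact type, that is, admits a positively transverse Liouville vector field. For every mass ratio, in both the planar and the spatial problem, this happens if and only if $c<H(L_4)$ or $c\geq 0$, where $H(L_4)$ is the highest critical value. A connected component is of restricted contact type if and only if it is compact or $c\geq0$. In particular, the theorem of Kim and Ruck on the planar equal-mass problem between the first two critical values extends to all mass ratios and to the spatial problem. As an application, the planar bounded component carries infinitely many periodic orbits at all energies between these two values, for every mass ratio.
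\end{abstract}

\maketitle

\centerline{\small \textbf{Keywords:} Restricted Three-Body Problem $\cdot$ Contact Type $\cdot$ Lagrange Points}
\smallskip
\centerline{\small \textbf{Mathematics Subject Classification:} 70F07 $\cdot$ 53D10 $\cdot$ 37J55}

\tableofcontents

\section{Introduction}

In the circular restricted three-body problem, a particle of negligible mass is attracted by two primaries on a circular Kepler orbit. In a frame rotating with the primaries this is an autonomous Hamiltonian system. On an energy level of contact type its flow is a reparametrized Reeb flow, and can be studied with holomorphic curves; see \cite{FvK18}. Albers, Frauenfelder, van Koert and Paternain \cite{AFvKP12} established the contact-type property for the regularized bounded components of the planar problem, below and slightly above the first critical value. Cho, Jung and Kim \cite{CJK20} did the same for the spatial problem. The property also holds at positive energies, and Nicholls \cite{Nic21} asked what happens in between.

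Two recent papers reach the second critical value in the planar problem. Liu and Salom\~ao \cite{LS26} treat sufficiently small mass ratios, and Kim and Ruck \cite{KR26} treat equal masses. Both also obtain contact forms slightly above that value, after cutting or capping off the unbounded part of the level. In this paper we answer the question at every regular energy and for every mass ratio, in the plane and in space.

Let $0<\mu<1$. We write $q=(x,y,z)$ and place the masses $m_1=1-\mu$ and $m_2=\mu$ at $e_1=(-\frac12,0,0)$ and $e_2=(\frac12,0,0)$. The center of mass is $(x_0,0,0)$, where $x_0=\mu-\frac12$. With $r_j=|q-e_j|$, the Hamiltonian is
\[
H(q,p)=\frac12|p|^2-V-G,\qquad V=\frac{m_1}{r_1}+\frac{m_2}{r_2},\qquad G=(x-x_0)p_y-yp_x .
\]
The planar problem is the restriction to $z=p_z=0$. The opposite sense of rotation, used in \cite{KR26}, is obtained by changing the signs of $y$ and $p_y$. The critical points of $H$ are the Lagrange points $L_1,\dots,L_5$, numbered so that the values $c_k=H(L_k)$ satisfy
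\[
c_1<c_2\leq c_3<c_4=c_5=-\frac32+\frac{m_1m_2}{2}\leq-\frac{11}{8}.
\]
Throughout, $c$ is a regular value of $H$.

We denote by $\Sigma_c$ the whole level $H^{-1}(c)$, including its unbounded part, with both collisions regularized. The forms $\lambda=p\,dq$ and $\omega=d\lambda$ extend to $\Sigma_c$, and a positive multiple of the Hamiltonian vector field $X_H$ extends to a nowhere vanishing vector field $X$; see Section~\ref{sec:reg}. A union $N$ of components of $\Sigma_c$ is of \emph{contact type} if it carries a one-form $\alpha$ with
\begin{equation}\label{eq:contact}
d\alpha=\omega|_N,\qquad \alpha(X)>0 .
\end{equation}
Equivalently, some Liouville vector field defined near $N$ is positively transverse to $N$. The sign is part of the definition, as in \cite{Nic21} and \cite[Theorem 1.1]{KR26}. If $\alpha$ can be chosen so that $\alpha-\lambda|_N$ is exact, then $N$ is of \emph{restricted contact type}.

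Our main result is the following classification.

\begin{theorem}\label{thm:main}
For every $0<\mu<1$ and every regular value $c$, the following hold in both the planar and the spatial problem.
\begin{itemize}
\item[$i)$] If $c<H(L_4)$, then $\Sigma_c$ is of contact type.
\item[$ii)$] If $H(L_4)<c<0$, then $\Sigma_c$ is not of contact type.
\item[$iii)$] If $c\geq0$, then $\Sigma_c$ is of contact type.
\end{itemize}
\end{theorem}

Thus the contact-type property survives the opening of all three necks. What is lost at the second critical value, where the component containing the primaries becomes non-compact, is the restricted contact-type property.

\begin{theorem}\label{thm:restricted}
For every $0<\mu<1$ and every regular value $c$, in both the planar and the spatial problem, a component of $\Sigma_c$ is of restricted contact type if and only if it is compact or $c\geq 0$. In particular, the regularized bounded component is of restricted contact type whenever $H(L_1)<c<H(L_2)$.
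\end{theorem}

For $\mu=\frac12$ in the plane, the last assertion is the main theorem of \cite{KR26}.

\begin{remark}
Part $iii)$ is elementary, and is noted in \cite{Nic21} for $c>0$. Part $ii)$ completes the results of that paper. There, periodic orbits of negative action are constructed for small mass ratios and energies between $-\sqrt2$ and $0$. They exclude contact forms in the spatial problem. In the planar problem they only exclude certain cohomology classes of $\alpha-\lambda$. We use long orbit segments far from the primaries instead. These exist for every mass ratio and exclude every class.
\end{remark}

\begin{remark}
On a non-compact component we impose no condition on $\alpha$ at infinity. So $ii)$ holds without any such condition, while $i)$ makes no claim about completeness of the Reeb flow. Primitives of the opposite sign, $\alpha(X)<0$, are not considered here.
\end{remark}

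The following application was obtained in \cite{KR26} for equal masses, by the argument given below, and in \cite{LS26} for small mass ratios.

\begin{theorem}\label{thm:orbits}
For every $0<\mu<1$ and every $H(L_1)<c<H(L_2)$, the flow on the regularized bounded component of the planar problem has infinitely many simple periodic orbits.
\end{theorem}

\begin{proof}
On a closed connected three-manifold, a contact form whose contact structure has torsion first Chern class has either two or infinitely many simple Reeb orbits \cite{CGHHL}. If there are exactly two, the manifold is $S^3$ or a lens space \cite{CGHHL23}. The bounded component is diffeomorphic to $\R P^3\#\R P^3$, see \cite{AFvKP12}, so it has finite second cohomology and infinite fundamental group. It remains to apply Theorem~\ref{thm:restricted}.
\end{proof}

The proof in \cite{KR26} rests on the separation of the effective potential in elliptic coordinates, which is particular to the planar equal-mass problem. We work in the original coordinates. Averaging along the flow reduces the problem to finding a function $F$, only continuous at collisions, for which $\lambda(X_H)-\dot F$ is non-negative and vanishes on no orbit segment. On compact components $F=yp_y$ does this (Section~\ref{sec:compact}).

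In Section~\ref{sec:high} we reach $c_4$. There we build an explicit $F$ from the angular momenta about the centers of the circles through the two triangular Lagrange points. This function is defined off a hypersurface $\mathcal S$, which turns out to be transverse to the flow. We cut $F$ off near $\mathcal S$ and near infinity, and absorb the error with a large multiple of a closed one-form dual to $\mathcal S$. In Section~\ref{sec:above} we show that at negative energies the closed form $\alpha-\lambda$ must have a non-zero period on a certain distant loop. Above $c_4$ the homology class of this loop is torsion, which gives $ii)$. All estimates are elementary and use no computer calculation.

\section{The circular restricted three-body problem}

We treat the planar problem ($n=2$) and the spatial problem ($n=3$) together. In the planar case, all terms involving $z$ are omitted. Our convention is $\iota_{X_H}\omega=-dH$, and a dot denotes the derivative along $X_H$.

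Let $J(x,y,z)=(-y,x,0)$. In terms of the velocity
\[
v=\dot q=(p_x+y,\;p_y-x+x_0,\;p_z)
\]
we have $H=\frac12|v|^2-\Omega$, where $\Omega=V+\frac12((x-x_0)^2+y^2)$, and
\begin{equation}\label{eq:motion}
\dot v_x=2v_y+\Omega_x,\qquad \dot v_y=-2v_x+\Omega_y .
\end{equation}
Setting $\nu_j=m_j(1-r_j^{-3})$ and $\nu=\nu_1+\nu_2$, we find
\begin{equation}\label{eq:grad}
\Omega_x=\nu_1\left(x+\tfrac12\right)+\nu_2\left(x-\tfrac12\right),\qquad \Omega_y=\nu y .
\end{equation}
We also record that
\begin{equation}\label{eq:action}
\lambda(X_H)=p\cdot v=|p|^2-G=\tfrac12|p|^2+V+c\qquad\text{on }H^{-1}(c).
\end{equation}

\subsection{Regularization}\label{sec:reg}

We recall Moser's regularization \cite{Mos70} in a chart. Near $e_j$ put
\begin{equation}\label{eq:moser}
p=\frac{P}{|P|^2},\qquad q-e_j=|P|^2Q-2(P\cdot Q)P,\qquad Q\neq0 .
\end{equation}
Then
\[
r_j=|P|^2|Q|,\quad r_jp=|Q|P,\quad r_j|p|^2=|Q|,\quad \lambda=-Q\,dP-d(P\cdot Q).
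\]
Adding the points with $P=0$ for $j=1,2$ gives a manifold $M$ on which $\lambda$ is smooth and $\omega=d\lambda$ is symplectic.

Fix a positive smooth function $f$ on $\R^n\setminus\{e_1,e_2\}$ with $f=r_j$ near $e_j$ and $f=1$ for $|q|\geq1$. The function $K_c=f\cdot(H-c)$ extends smoothly to $M$, and equals $\frac12|Q|-m_j$ at $P=0$. We set
\[
\Sigma_c=K_c^{-1}(0),\qquad X=X_{K_c}|_{\Sigma_c}.
\]
Thus $\Sigma_c$ is the union of $H^{-1}(c)$, where $X=fX_H$, and the two \emph{collision spheres} $\{P=0,\ |Q|=2m_j\}$. Since $dP(X)\neq0$ on these spheres, the collision times of an orbit are isolated. The planar level is an invariant submanifold of the spatial one.

If $r_j\to0$ on $H^{-1}(c)$, then $r_j|v|^2\to2m_j$, so $P\to0$ and $|Q|\to 2m_j$. Hence the projection $q\colon\Sigma_c\to\R^n$ is proper. As $|v|$ grows at most linearly in $|q|$, the flow $\psi^t$ of $X$ is complete.

A form $\alpha$ satisfying \eqref{eq:contact} is a contact form, because $X$ spans $\ker\omega|_N$. Pulling $\alpha-\lambda|_N$ back to a tubular neighborhood and adding $\lambda$ extends $\alpha$ to a primitive of $\omega$. Its Liouville vector field $Y$ satisfies $Y(K_c)=\alpha(X)>0$ along $N$. If $\alpha-\lambda|_N$ is exact, the extension can be made to all of $M$.

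\subsection{Hill's regions}

The Hill's region is
\[
\mathfrak K_c=q(\Sigma_c)=\{\Omega\geq-c\}\cup\{e_1,e_2\}.
\]
The projection $q$ is proper with connected fibers. So the components of $\Sigma_c$ correspond to those of $\mathfrak K_c$, and the compact ones to the bounded ones.

\begin{lemma}\label{lem:hill}
The region $\mathfrak K_c$ has exactly one unbounded component. On every bounded component we have $\nu<0$.
\end{lemma}

\begin{proof}
The set $\{(x-x_0)^2+y^2\geq2|c|\}$ is connected, unbounded and contained in $\mathfrak K_c$. Let $q\in\mathfrak K_c$ satisfy $\nu(q)\geq0$, and increase $|y|$ while keeping $x$ and $z$ fixed. Then $r_1$, $r_2$ and hence $\nu$ increase, so $\Omega$ increases by \eqref{eq:grad}. This ray therefore stays in $\mathfrak K_c$ and joins $q$ to the above set. Since $\nu>0$ outside a ball, both assertions follow.
\end{proof}

\subsection{Averaging along the flow}

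Call a function on an open subset of $H^{-1}(c)$ \emph{weakly positive} if it is non-negative and does not vanish identically on any orbit segment of positive duration. Since $X=fX_H$ with $f>0$, the hypothesis of the next lemma may be checked with $X_H$ in place of $X$. Averaging a primitive along the flow is a standard device, closely related to the criterion of Sullivan and McDuff for contact type \cite{Sul76,McD87}.

\begin{lemma}\label{lem:average}
Let $N$ be a union of components of $\Sigma_c$ and let $\lambda'$ be a smooth primitive of $\omega|_N$. Let $F\colon N\to\R$ be continuous, and smooth away from the collision spheres. If $\lambda'(X)-X(F)$ is weakly positive on $N\cap H^{-1}(c)$, then there is a smooth one-form $\alpha$ satisfying \eqref{eq:contact} such that $\alpha-\lambda'$ is exact.
\end{lemma}

\begin{proof}
For $\xi\in N$, the function $s\mapsto\int_0^s\lambda'(X)(\psi^t\xi)\,dt-F(\psi^s\xi)$ is continuous, and strictly increasing between collision times. Hence the continuous function
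\[
\delta(\xi)=\int_0^1\lambda'(X)(\psi^t\xi)\,dt-F(\psi^1\xi)+F(\xi)
\]
is positive. Choose a smooth function $F'$ on $N$ with $|F'-F|<\frac12\min\{\delta,\delta\circ\psi^{-1}\}$ pointwise, and set
\[
\alpha=\int_0^1(\psi^t)^*(\lambda'-dF')\,dt .
\]
Since $\iota_Xd\lambda'=0$, Cartan's formula shows that $\alpha-\lambda'$ is exact. Finally,
\[
\alpha(X)(\xi)=\delta(\xi)-(F'-F)(\psi^1\xi)+(F'-F)(\xi)>0 .\qedhere
\]
\end{proof}

\section{Below the second critical value}\label{sec:compact}

\begin{proposition}\label{prop:compact}
Every compact component of $\Sigma_c$ is of restricted contact type.
\end{proposition}

\begin{proof}
Let $F=yp_y$. In the chart \eqref{eq:moser} we have $|F|\leq r_j|p|=|P||Q|$, so $F$ extends continuously by zero to the collision spheres. By \eqref{eq:motion} and \eqref{eq:grad}, $\dot p_y=\dot v_y+v_x=-v_x+\nu y$. Since $p_x=v_x-y$, we obtain
\begin{equation}\label{eq:simple}
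\lambda(X_H)-\dot F=p_xv_x+v_z^2-y\dot p_y=v_x^2+v_z^2-\nu y^2 .
\end{equation}
By Lemma~\ref{lem:hill} this is non-negative on a compact component. If it vanishes on an orbit segment, then $y$, $v_x$ and $v_z$ vanish there, and so does $v_y=\dot y$. The orbit is then an equilibrium, which is impossible at a regular value. Now apply Lemma~\ref{lem:average} with $\lambda'=\lambda$.
\end{proof}

\begin{remark}
The right-hand side of \eqref{eq:simple} is the derivative of $H$ along the linear Liouville vector field $p_x\partial_{p_x}+y\partial_y+p_z\partial_{p_z}$. This field plays the role of $Y_1$ in \cite[Section 3]{KR26}, which is also only weakly transverse. The forms satisfying \eqref{eq:contact} make up a convex set. By Gray stability, the contact structure obtained here on a compact component is therefore isotopic to any other one arising from \eqref{eq:contact}.
\end{remark}

\section{Below the highest critical value: proof of Theorem \ref{thm:main} i)}\label{sec:high}

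In this section $c<c_4$, and we write $w=x+iy$.

\subsection{Angular momenta}

Define
\[
b=v_y+2x,\qquad g=xv_y-yv_x+x^2+y^2-\tfrac34 .
\]
For $a\in\R$, the vertical angular momentum about the point $(a,0,0)$, measured in a non-rotating frame centered at that point, is
\begin{equation}\label{eq:Ga}
G_a=(x-a)v_y-yv_x+(x-a)^2+y^2=a^2+\tfrac34+g-ab .
\end{equation}
For the two primaries we put
\[
g_1=G_{-1/2}-1=g+\tfrac b2,\qquad g_2=G_{1/2}-1=g-\tfrac b2 .
\]
Equations \eqref{eq:motion} and \eqref{eq:grad} give
\begin{equation}\label{eq:bdot}
\dot b=\nu y,\qquad \dot g=x\Omega_y-y\Omega_x=\tfrac12(\nu_2-\nu_1)y,
\end{equation}
and therefore
\begin{equation}\label{eq:B}
g\dot b-b\dot g=yB,\qquad B:=\nu_1g_1+\nu_2g_2 .
\end{equation}
The next lemma is the first of two estimates that use the energy bound. It is proved in Appendix~\ref{app:B}.

\begin{lemma}\label{lem:B}
We have $B>0$ on $\{H<c_4\}$. In particular, $b$ and $g$ have no common zero there.
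\end{lemma}

\subsection{A transverse hypersurface}

Set
\[
\mathcal S=H^{-1}(c)\cap\{b=0,\ g>0\},
\]
and consider the complex-valued function
\begin{equation}\label{eq:Phi}
\Phi=bw-g=w^2+\tfrac34+y(v_x+iv_y).
\end{equation}
Its imaginary part is $by$. If $y=0$, then $\Phi=x^2+\frac34>0$, and if $b=0$, then $\Phi=-g$. Hence on $\{H<c_4\}$,
\begin{equation}\label{eq:slit}
\Phi\in(-\infty,0]\quad\Longleftrightarrow\quad b=0\ \text{ and }\ g>0 .
\end{equation}

\begin{lemma}\label{lem:section}
The set $\mathcal S$ is a smooth hypersurface of $\Sigma_c$, closed as a subset and transverse to $X$. Every orbit starting outside a certain compact subset of $\Sigma_c$ meets $\mathcal S$ at some time $t\in[0,12\pi]$.
\end{lemma}

\begin{proof}
Where $b=0$ we have $B=\nu g$, so by Lemma~\ref{lem:B} the numbers $\nu$ and $g$ are non-zero and of the same sign. Thus
\begin{equation}\label{eq:S}
\mathcal S=H^{-1}(c)\cap\{b=0,\ \nu\geq0\}.
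\end{equation}
Since $\nu<0$ near the primaries, $\mathcal S$ is closed in $\Sigma_c$. On $\mathcal S$ we have $\Phi<0$, hence $y\neq0$, and hence $\dot b=\nu y\neq0$. This proves the first assertion.

Consider an orbit that stays in $\{|q|\geq5\}$ for $t\in[0,12\pi]$. There $X=X_H$, $\nu>0$, $V<\frac14$ and $|\nabla V|<\frac14$. As $c<-\frac{11}8$,
\[
|v|^2=|w-x_0|^2+2V+2c<|w-x_0|^2-\tfrac94 .
\]
We use the guiding center $\zeta=w-x_0-\frac i2\dot w$, familiar from motion in a magnetic field. The last inequality gives
\[
\left|\frac{\zeta}{w-x_0}-1\right|<\frac12,\qquad\text{hence}\qquad |\zeta|>\frac34\quad\text{and}\quad\re\frac{w-x_0}{\zeta}>\frac23 .
\]
By \eqref{eq:motion}, $\dot\zeta=-\frac i2(w-x_0+V_x+iV_y)$, so
\[
\frac{d}{dt}\arg\zeta=-\frac12\re\frac{w-x_0+V_x+iV_y}{\zeta}<-\frac12\left(\frac23-\frac13\right)=-\frac16 .
\]
Thus $\zeta$ makes a full turn around the origin. Since $|\zeta|>|x_0|$, the function $b=2(\re\zeta+x_0)$ changes sign, and by \eqref{eq:S} the orbit meets $\mathcal S$. The initial points of all other orbits lie in the compact set $\bigcup_{0\leq t\leq12\pi}\psi^{-t}(\Sigma_c\cap\{|q|\leq5\})$.
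\end{proof}

\begin{lemma}\label{lem:beta}
There is a closed one-form $\beta$ on $\Sigma_c$ such that $\beta(X)\geq0$ everywhere, and $\beta(X)\geq1$ both on $\mathcal S$ and outside a compact set.
\end{lemma}

\begin{proof}
Choose a compactly supported smooth function $\eta\colon\R\to[0,1]$ with $\eta=1$ on $[0,12\pi]$. By Lemma~\ref{lem:section}, the set $\{(t,\xi)\mid\psi^t\xi\in\mathcal S\}$ is a submanifold of $\R\times\Sigma_c$, closed as a subset, whose projection to $\Sigma_c$ is a local diffeomorphism. So, for $\xi$ near any given point, the times $t\in\operatorname{supp}\eta$ with $\psi^t\xi\in\mathcal S$ are among finitely many distinct smooth hitting times $t_l(\xi)$. The local expressions
\[
\beta=-\sum_l\eta(t_l)\,dt_l
\]
define a smooth closed one-form on $\Sigma_c$. As $dt_l(X)=-1$, we have $\beta(X)=\sum_l\eta(t_l)$, and the claim follows from Lemma~\ref{lem:section}.
\end{proof}

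\subsection{A primitive away from the hypersurface}

Let $\mathcal U=\{H<c_4\}\setminus\{b=0,\ g>0\}$, an open subset of the unregularized phase space. By \eqref{eq:slit}, the angle
\[
\phi=\Arg\Phi\in(-\pi,\pi)
\]
is smooth on $\mathcal U$. Where $b\neq0$ we define
\[
a=\frac gb,\qquad R=\sqrt{a^2+\tfrac34},\qquad\rho=|w-a| .
\]
Since $\Phi=b(w-a)$, we have $\rho>0$. In view of \eqref{eq:Ga}, the number $a$ is determined by $G_a=R^2$. In other words, the particle has the same angular momentum about $(a,0)$ as a particle at rest on the circle with center $(a,0)$ through the triangular points $(0,\pm\frac{\sqrt3}{2})$. We set
\begin{equation}\label{eq:F}
F=(a-x_0)y+\left(a^2+\tfrac34\right)\phi .
\end{equation}

\begin{lemma}\label{lem:F}
The function $F$ extends smoothly to $\mathcal U$ and vanishes where $y=0$. Its restriction to $H^{-1}(c)\setminus\mathcal S$ extends continuously by zero to the collision spheres.
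\end{lemma}

\begin{proof}
At points of $\mathcal U$ with $b=0$ we have $g<0$. Where $g<0$, put $\tau=-b/g$. Then $\Phi=-g(1+\tau w)$, and \eqref{eq:F} becomes
\begin{equation}\label{eq:Ftau}
F=-x_0y+\im\left(\frac34\Log(1+\tau w)+\frac{\Log(1+\tau w)-\tau w}{\tau^2}\right).
\end{equation}
This is smooth across $\tau=0$. Both \eqref{eq:F} and \eqref{eq:Ftau} vanish for $y=0$.

Let $q\to e_j$ on $H^{-1}(c)$. Then $|y||v|\to0$, so $\Phi\to1$ by \eqref{eq:Phi}, and $\phi\to0$. Along points with $|g|\leq2|b|$ we have $|a|\leq2$, and $F\to0$ by \eqref{eq:F}. At the remaining points, $|w|<1$ and $\re\Phi>0$ force $g<0$, and $|\tau|<\frac12$. The right-hand side of \eqref{eq:Ftau} is uniformly continuous on $\{|\tau|\leq\frac12,\ |w|\leq1\}$ and vanishes for real $w$. So $F\to0$ in this case too.
\end{proof}

Where $b\neq0$, the derivative of \eqref{eq:F} with respect to $a$ at fixed $q$ is
\[
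A=y+2a\phi+\frac{R^2y}{\rho^2}.
\]
Our second estimate determines its sign. It is proved in Appendix~\ref{app:A}.

\begin{lemma}\label{lem:A}
If $H<c_4$, $b\neq0$ and $y\neq0$, then $yA>0$.
\end{lemma}

\begin{proposition}\label{prop:positive}
The function $\lambda(X_H)-\dot F$ is weakly positive on $H^{-1}(c)\setminus\mathcal S$.
\end{proposition}

\begin{proof}
Assume first that $b\neq0$. Let $v_\rho$ and $v_\phi$ be the radial and angular components of $(v_x,v_y)$ with respect to the center $(a,0)$, that is,
\[
\rho v_\rho=(x-a)v_x+yv_y,\qquad\rho v_\phi=(x-a)v_y-yv_x .
\]
The relation $G_a=R^2$ reads
\begin{equation}\label{eq:vphi}
\rho v_\phi=R^2-\rho^2 .
\end{equation}
Locally $\phi$ differs from $\arg(w-a)$ by a constant, so $\dot\phi=v_\phi/\rho+\dot a\,y/\rho^2$. Hence
\begin{align*}
\dot F&=(a-x_0)v_y+\frac{R^2}{\rho}v_\phi+A\dot a,\\
\lambda(X_H)&=|v|^2+(x-x_0)v_y-yv_x=|v|^2+\rho v_\phi+(a-x_0)v_y .
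\end{align*}
By \eqref{eq:B}, $\dot a=-yB/b^2$. Subtracting and using \eqref{eq:vphi}, we arrive at
\begin{equation}\label{eq:key}
\lambda(X_H)-\dot F=v_\rho^2+v_z^2+\frac{B}{b^2}\,yA .
\end{equation}
By Lemmas~\ref{lem:B} and~\ref{lem:A} this is non-negative. Since $\{b\neq0\}$ is dense in $\mathcal U$, we get $\lambda(X_H)-\dot F\geq0$ on all of $\mathcal U$.

Suppose that equality holds along an orbit segment. If $b$ does not vanish identically there, pass to a subsegment on which $b\neq0$. By \eqref{eq:key} and the two lemmas, $y=v_\rho=v_z=0$ on it. Then $v_y=\dot y=0$ and $v_x=\pm v_\rho=0$. If instead $b$ vanishes identically, then so does $y$, by \eqref{eq:B}. Hence $v_y=0$ and $x=\frac12(b-v_y)=0$, so $v_x=0$. Moreover $F=0$, and therefore $0=\lambda(X_H)-\dot F=v_z^2$. In both cases the orbit is an equilibrium, contrary to the regularity of $c$.
\end{proof}

\subsection{The contact form}

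\begin{proof}[Proof of Theorem~\ref{thm:main} $i)$]
Let $\beta$ be as in Lemma~\ref{lem:beta}. The union of $\{\beta(X)\leq\frac12\}$ and the collision spheres is compact and disjoint from $\mathcal S$. Choose a smooth function $\chi$ with compact support in $\Sigma_c\setminus\mathcal S$ that equals $1$ on an open neighborhood $\mathcal V$ of this union. By Lemma~\ref{lem:F}, the function $\chi F$ is continuous on $\Sigma_c$ and smooth away from the collision spheres.

The function $\lambda(X)-X(\chi F)$ is continuous on the closed set $\Sigma_c\setminus\mathcal V$. By \eqref{eq:action}, it exceeds $c$ outside a compact set. So there is $k>0$ such that it exceeds $-k/2$ on $\Sigma_c\setminus\mathcal V$. Put $\lambda'=\lambda+k\beta$. Then
\[
\lambda'(X)-X(\chi F)>0\qquad\text{on }\Sigma_c\setminus\mathcal V,
\]
while
\[
\lambda'(X)-X(\chi F)\geq\lambda(X)-X(F)\qquad\text{on }\mathcal V\cap H^{-1}(c).
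\]
By Proposition~\ref{prop:positive}, $\lambda'(X)-X(\chi F)$ is weakly positive on $H^{-1}(c)$. Lemma~\ref{lem:average} now yields a form $\alpha$ on $\Sigma_c$ satisfying \eqref{eq:contact}.
\end{proof}

\section{The obstruction at infinity: end of the proofs}\label{sec:above}

\subsection{Long excursions}

In this subsection we consider the planar problem at an energy $c<0$. In polar coordinates $(r,\theta)$ about the center of mass, with conjugate momenta $(p_r,G)$,
\[
H=\frac12p_r^2+\frac{G^2}{2r^2}-V-G .
\]
For $r$ large and $|p_r|\leq1$, the equation $H=c$ has two distinct roots $G$. The smaller one,
\begin{equation}\label{eq:root}
G=r^2-r\sqrt{r^2+2V+2c-p_r^2},
\end{equation}
satisfies $|G|\leq|p_r^2-2V-2c|$, and so is uniformly bounded. For $r_0$ large, \eqref{eq:root} defines a region
\[
\mathcal E\cong\{(r,\theta,p_r)\mid r\geq r_0,\ \theta\in\R/2\pi\Z,\ |p_r|\leq1\}
\]
in the non-compact component of $\Sigma_c$. On $\mathcal E$ we have $\dot r=p_r$ and $\ddot r=G^2r^{-3}+\partial_rV=-r^{-2}+O(r^{-3})$. We fix $r_0>4$ so large that
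\begin{equation}\label{eq:far}
-\frac2{r^2}\leq\ddot r\leq-\frac1{2r^2},\qquad\frac2r+\frac{G^2}{2r^2}+V\leq\frac{|c|}2\qquad\text{on }\mathcal E .
\end{equation}
Let $\ell\subset\mathcal E$ be the loop $\{r=r_0,\ p_r=0\}$, oriented by $\theta$. It generates $H_1(\mathcal E;\Z)$.

\begin{proposition}\label{prop:obstruction}
Let $c<0$. If a one-form $\alpha$ on $\mathcal E$ satisfies $d\alpha=\omega|_{\mathcal E}$ and $\alpha(X)>0$, then $\int_\ell(\alpha-\lambda)\neq0$.
\end{proposition}

\begin{proof}
Otherwise $\alpha=\lambda+dW$ for a smooth function $W$ on $\mathcal E$. Given $r_*>r_0$, consider an orbit through a point of $\mathcal E$ with $r=r_*$ and $p_r=0$. As long as it stays in $\mathcal E$, the radius decreases in both time directions. Integrating the lower bound for $\ddot r$ in \eqref{eq:far} gives $p_r^2\leq4/r<1$, so the orbit can leave $\mathcal E$ only through $r=r_0$. Since $\ddot r\leq-1/(2r_*^2)$, it does so in finite time in both directions.

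We obtain an orbit segment $\gamma\subset\mathcal E$, of duration at least $2(r_*-r_0)$, with both endpoints in the compact set $\mathcal E_0=\mathcal E\cap\{r=r_0\}$. Along $\gamma$, \eqref{eq:action} and \eqref{eq:far} give $\lambda(X_H)\leq c/2$. Consequently,
\[
0<\int_\gamma\alpha\leq c\,(r_*-r_0)+2\max_{\mathcal E_0}|W| ,
\]
which is absurd for large $r_*$.
\end{proof}

The relations $2\gamma_j+\sigma=0$ in the next proof appear in \cite[Section 2]{Nic21}.

\begin{lemma}\label{lem:torsion}
If $c_4<c<0$, then $2[\ell]=0$ in $H_1(\Sigma_c;\Z)$.
\end{lemma}

\begin{proof}
In the plane,
\[
\Omega=\sum_{j=1}^2m_j\left(\frac1{r_j}+\frac{r_j^2}2\right)-\frac{m_1m_2}2\geq-c_4 .
\]
So $v\neq0$ on $H^{-1}(c)$, and $(q,v/|v|)$ identifies $H^{-1}(c)$ with $(\R^2\setminus\{e_1,e_2\})\times S^1$. Let $\gamma_j$ be the class of a small positive loop around $e_j$ with constant $v/|v|$, and let $\sigma$ be the class of the fiber. Along $\ell$, the position winds once around both primaries and $v$ is tangent to the circle $r=r_0$. Hence $[\ell]=\gamma_1+\gamma_2+\sigma$.

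In complex notation, \eqref{eq:moser} reads $p=P/|P|^2$ and $q-e_j=-P^2\overline Q$. By the implicit function theorem, $\Sigma_c$ contains a disk $\{|P|\leq\varepsilon,\ Q=Q(P)\}$ with $Q(P)$ real and positive. Along its boundary, $q$ winds twice around $e_j$ and $p$ winds once around the origin. For small $\varepsilon$ the velocity also winds once, since $v-p$ is bounded and $|p|=1/\varepsilon$. Thus $2\gamma_j+\sigma=0$ in $H_1(\Sigma_c;\Z)$ for $j=1,2$. Adding the two relations proves the lemma.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main} $ii)$ and $iii)$]
A form satisfying \eqref{eq:contact} on the spatial level restricts to such a form on the planar level, so for $ii)$ it suffices to treat the plane. If $c_4<c<0$ and $\alpha$ satisfies \eqref{eq:contact}, then the closed form $\alpha-\lambda$ has zero integral over $\ell$, by Lemma~\ref{lem:torsion}. This contradicts Proposition~\ref{prop:obstruction}.

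If $c\geq0$, then $\lambda(X)=f\cdot(\frac12|p|^2+V+c)$ is positive on $H^{-1}(c)$, and it extends by the value $2m_j$ to the collision sphere over $e_j$. So $\alpha=\lambda$ satisfies \eqref{eq:contact}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:restricted}]
Compact components are covered by Proposition~\ref{prop:compact}, and for $c\geq0$ we may take $\alpha=\lambda$. Let $c<0$. By Lemma~\ref{lem:hill} there is exactly one non-compact component. It contains $\mathcal E$, in the spatial problem as well as in the planar one. By Proposition~\ref{prop:obstruction}, it carries no form satisfying \eqref{eq:contact} for which $\alpha-\lambda$ is exact.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:B}}\label{app:B}

We write $H-c_4$ as a convex combination of two rotating Kepler energies. Since $\sum_jm_j(r_j^2-z^2)=(x-x_0)^2+y^2+m_1m_2$, we have
\begin{equation}\label{eq:split}
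H-c_4=m_1h_1+m_2h_2,\qquad h_j=\frac12|v|^2-\frac1{r_j}-\frac{r_j^2-z^2}2+\frac32 .
\end{equation}
Let $u_j=v+J(q-e_j)$. Then $g_j+1=u_j\cdot J(q-e_j)$ and $|J(q-e_j)|^2=r_j^2-z^2$, so
\begin{equation}\label{eq:hj}
2h_j=|u_j|^2-2g_j+1-\frac2{r_j}.
\end{equation}
Put $s_j=1/r_j$ and $T_j=g_j(1-s_j)$. From $|u_j|\geq s_j|g_j+1|$ we get
\[
2h_j\geq\bigl(s_jg_j-(1-s_j)\bigr)^2-2T_j .
\]
The square is non-negative, and it is also at least $-4s_jg_j(1-s_j)$. Hence
\begin{equation}\label{eq:hT}
h_j\geq-T_j,\qquad h_j\geq-(1+2s_j)T_j .
\end{equation}
The first of these inequalities and the definition of $h_j$ show that
\begin{equation}\label{eq:neg}
h_j<0\quad\Longrightarrow\quad T_j>0\ \text{ and }\ |v|^2<r_j^2+\frac2{r_j}-3=(r_j-1)^2\left(1+\frac2{r_j}\right).
\end{equation}

Now let $H<c_4$. We have to prove that
\[
B=\sum_{j=1}^2m_j(1+s_j+s_j^2)T_j
\]
is positive. By \eqref{eq:split}, one of the $h_j$ is negative. The argument is symmetric in the two indices, so assume that $h_2<0$. Then $T_2>0$, and we may assume that $T_1<0$.

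We claim that $r_1>\frac12$. Otherwise $|r_2-1|\leq r_1$ gives $r_2\geq\frac12$, and \eqref{eq:neg} yields $|v|^2<5r_1^2$. Then
\[
g_1+1\leq r_1|v|+r_1^2\leq\frac{\sqrt5+1}4<1 .
\]
So $g_1<0$ and $s_1>1$, contradicting $T_1<0$.

Thus $s_1<2$. Also $r_2\leq1+r_1$, that is, $s_2\geq s_1/(1+s_1)$. It follows that
\[
(1+s_2)(1+2s_1)\geq1+3s_1\geq1+s_1+s_1^2 .
\]
By \eqref{eq:split} and \eqref{eq:hT}, we have $m_2T_2>m_1(1+2s_1)|T_1|$. Therefore
\[
B\geq(1+s_2)m_2T_2-(1+s_1+s_1^2)m_1|T_1|>0 ,
\]
as required. \qed

\section{Proof of Lemma \ref{lem:A}}\label{app:A}

We keep the notation of Appendix~\ref{app:B}, and use the energy bound only through $\min\{h_1,h_2\}<0$. The substitution $(x,v_y)\mapsto(-x,-v_y)$ interchanges $h_1$ and $h_2$, changes the signs of $b$, $a$ and $\phi$, and preserves $y$ and $A$. So we may assume that $b>0$. Then $w-a=\rho e^{i\phi}$ with $0<|\phi|<\pi$, and
\[
A=\frac\phi\rho\,D,\qquad D:=(\rho^2+R^2)\frac{\sin\phi}\phi+2a\rho .
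\]
Since $\phi$ and $y$ have the same sign, we must show that $D>0$. Suppose that $D\leq0$. Then $a<0$.

From $v_y=v_\rho\sin\phi+v_\phi\cos\phi$, $x=a+\rho\cos\phi$ and \eqref{eq:vphi} we obtain
\[
\rho b=yv_\rho+(\rho^2+R^2)\cos\phi+2a\rho .
\]
The inequality $\tan t\geq t$ on $[0,\frac\pi2)$ gives $2\sin\phi/\phi\geq1+\cos\phi$. Hence
\[
0\geq2D\geq(\rho^2+R^2+2a\rho)+(\rho b-yv_\rho),
\]
and since $b>0$,
\begin{equation}\label{eq:large}
|y||v|>\rho^2+R^2+2a\rho=(\rho+a)^2+\tfrac34 .
\end{equation}

Choose $j$ with $h_j<0$. By \eqref{eq:neg}, $g_j(r_j-1)>0$. If $r_j<1$, then \eqref{eq:neg} also gives
\[
y^2|v|^2\leq r_j^2|v|^2<r_j(1-r_j)^2(r_j+2)\leq\frac4{27}\cdot3<\frac9{16},
\]
contradicting \eqref{eq:large}. So $r_j>1$ and $g_j>0$. Because $g_2=b(a-\frac12)<0$, we must have $j=1$. From $g_1=b(a+\frac12)>0$ and $a<0$ we conclude that
\begin{equation}\label{eq:range}
-\tfrac12<a<0,\qquad b>2g_1,\qquad R>|a|+\tfrac12>2|a| .
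\end{equation}
Now \eqref{eq:large} yields
\[
\rho|v|\geq|y||v|>2\rho(R+a)>\rho ,
\]
so $|v|>1$. By \eqref{eq:neg}, $r_1^2+2/r_1>4$. The function $r^2+2/r$ is increasing for $r\geq1$ and equals $3.81$ at $r=\frac85$. Therefore $r_1>\frac85$.

Let $u=v_y+x+\frac12$ be the second component of $u_1$. Using \eqref{eq:range}, \eqref{eq:hj} and $h_1<0$, we find
\[
u+x-\frac12=b>2g_1>u^2+1-\frac2{r_1}.
\]
Thus
\[
x>\left(u-\frac12\right)^2+\frac54-\frac2{r_1}>0>a .
\]
It follows that $|\phi|<\frac\pi2$, and so $\sin\phi/\phi>\frac12$. Together with \eqref{eq:range}, this gives
\[
D>\tfrac12(\rho^2+R^2)+2a\rho\geq\rho(R+2a)>0,
\]
a contradiction. \qed

\begin{thebibliography}{99}

\bibitem{AFvKP12}
P.~Albers, U.~Frauenfelder, O.~van Koert and G.~P. Paternain.
\newblock Contact geometry of the restricted three-body problem.
\newblock {\em Comm. Pure Appl. Math.}, 65(2):229--263, 2012.

\bibitem{CJK20}
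W.~Cho, H.~Jung and G.~Kim.
\newblock The contact geometry of the spatial circular restricted 3-body problem.
\newblock {\em Abh. Math. Semin. Univ. Hambg.}, 90:161--181, 2020.

\bibitem{CGHHL23}
D.~Cristofaro-Gardiner, U.~Hryniewicz, M.~Hutchings and H.~Liu.
\newblock Contact three-manifolds with exactly two simple Reeb orbits.
\newblock {\em Geom. Topol.}, 27:3801--3831, 2023.

\bibitem{CGHHL}
D.~Cristofaro-Gardiner, U.~Hryniewicz, M.~Hutchings and H.~Liu.
\newblock Proof of Hofer--Wysocki--Zehnder's two or infinity conjecture.
\newblock arXiv:2310.07636, to appear in {\em J. Amer. Math. Soc.}

\bibitem{FvK18}
U.~Frauenfelder and O.~van Koert.
\newblock {\em The Restricted Three-Body Problem and Holomorphic Curves}.
\newblock Birkh\"auser, 2018.

\bibitem{KR26}
S.~Kim and K.~Ruck.
\newblock On the contact geometry of the equal mass restricted three-body problem.
\newblock arXiv preprint, November 2026.

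\bibitem{LS26}
L.~Liu and P.~A.~S. Salom\~ao.
\newblock The dynamics through the first two Lagrange necks in the small-mass restricted three-body problem.
\newblock arXiv:2611.09034, 2026.

\bibitem{McD87}
D.~McDuff.
\newblock Applications of convex integration to symplectic and contact geometry.
\newblock {\em Ann. Inst. Fourier}, 37(1):107--133, 1987.

\bibitem{Mos70}
J.~Moser.
\newblock Regularization of Kepler's problem and the averaging method on a manifold.
\newblock {\em Comm. Pure Appl. Math.}, 23:609--636, 1970.

\bibitem{Nic21}
R.~Nicholls.
\newblock Second species orbits of negative action and contact forms in the circular restricted three-body problem.
\newblock arXiv:2108.05741, 2021.

\bibitem{Sul76}
D.~Sullivan.
\newblock Cycles for the dynamical study of foliated manifolds and complex manifolds.
\newblock {\em Invent. Math.}, 36:225--255, 1976.

\end{thebibliography}

\end{document}
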